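\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[defn]{Example}
\newtheorem{notation}[defn]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Reconstruction threshold of the Kimura model]{The reconstruction threshold of the Kimura 3-parameter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much evolution a tree can undergo, under the continuous-time Kimura 3-parameter model, before its leaves forget the nucleotide at the root. We prove that the Kesten--Stigum bound is the exact threshold for all values of the three rates and on every tree. On regular and Galton--Watson trees reconstruction also fails at the threshold. The proof rests on an explicit measure of information which is subadditive at the nodes and contracts by the squared second eigenvalue along the edges, and it allows different rates on each edge. As consequences, we locate the phase transition in the sequence length needed to infer a Kimura phylogeny, and we show that the Kesten--Stigum bound is exact on an open subset of the four-state general Markov model.
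\end{abstract}

\maketitle

\section{Introduction}

A central aim of mathematical phylogenetics is to infer large trees from alignments of realistic length. For the Kimura 3-parameter model \cite{Kim81}, Casanellas and Fern\'andez-S\'anchez \cite{CFS} used Fourier coordinates to obtain a minimal set of local equations at the biologically meaningful points, with the purpose of bringing trees with many leaves within reach of algebraic methods. Whatever equations or methods are used, the deep part of a tree can be inferred only to the extent that the leaves carry information about the deep nodes.

The \emph{reconstruction problem} asks when this information survives as the depth tends to infinity. Consider a $d$-ary tree and a substitution matrix whose second eigenvalue has modulus $\theta$. By the work of Kesten and Stigum \cite{KS}, the information survives if $d\theta^2>1$. For binary phylogenies in this range, with reversible substitutions and discretized branch lengths, $O(\log n)$ sites suffice to infer a tree with $n$ leaves \cite{Roch}. Beyond the reconstruction threshold a power of $n$ is necessary \cite{Mos04,MRS}. The two results meet when the Kesten--Stigum bound is exact, and whether it is exact depends on the model.

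Our main goal is to prove that the bound is exact for the whole continuous-time Kimura 3-parameter family. We show that on any finite tree, with arbitrary rates on each edge, the information about the root is at most
\[
\frac{25}{16}\sum_{v\in\Pi}\ \prod_{e\text{ above }v}\theta_e^{\,2}
\]
for every set $\Pi$ of nodes separating the root from the leaves. A finer estimate in terms of flows also holds (Theorem \ref{main}). We deduce the threshold on arbitrary trees, and the absence of reconstruction at the critical point on regular and Galton--Watson trees (Corollaries \ref{RY} and \ref{regular}). If transitions are at least as frequent as each type of transversion, the threshold does not change when the nucleotides are recoded as purines and pyrimidines. We then obtain an explicit lower bound for the sequence length beyond the threshold (Corollary \ref{sites}). Finally, on regular trees the bound stays exact for \emph{all} stochastic matrices close to a Kimura matrix with a strict transition bias (Theorem \ref{open}).

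The Kesten--Stigum bound is exact for two symmetric states \cite{BRZ,EKPS} and for nearly symmetric binary channels \cite{BCMR}. It is not exact for symmetric models with five or more states \cite{Sly}, for analogues of the Kimura 2-parameter model with eight or more states \cite{LJN}, or for some DNA models with very unequal base frequencies \cite{LN}. Four symmetric states form the borderline case. This is the Jukes--Cantor model, for which exactness was predicted in \cite{MM} and the threshold was asked for in \cite{DMR}. Mossel, Sly and Sohn \cite{MSS} proved exactness for large degrees. Two recent preprints of OpenAI prove it on all regular and Poisson trees \cite{OAIa} and give a capacity criterion on trees of bounded degree \cite{OAIb}. They are the closest earlier work. Their argument rests on computer-verified inequalities for distributions invariant under all $24$ permutations of the nucleotides. The Kimura model lacks this symmetry, and when its two smaller rates differ it cannot be obtained by adding noise to the Jukes--Cantor model with the same $\theta$ (Remark \ref{scope}). Our proof does not use the results of \cite{OAIa,OAIb} and can be checked by hand.

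The paper has the following structure. Section 2 recalls the model and its Fourier coordinates and introduces a functional $M$ on posterior distributions. In section 3 we prove that $M$ contracts by $\theta^2$ along an edge. In section 4 we prove that it is subadditive, with a cubic saving, when two subtrees are joined. Section 5 contains the main theorem and its consequences.

\section{Preliminaries}

Let $T$ be a locally finite tree with root $o$. The parent of a node $v\ne o$ is denoted by $v^-$. Infinite trees are assumed to have no leaves, since finite branches play no role. A \emph{cutset} is a finite set of nodes that meets every path from $o$ to a leaf, or to infinity if $T$ is infinite. A \emph{unit flow} is a function $\varphi\geq0$ on the nodes such that $\varphi(o)=1$ and, except at the leaves, $\varphi(v)$ is the sum of the values at the children of $v$.

\subsection{Kimura matrices}
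We identify the nucleotides with the group
\[
\Gamma=\ZZ/(2)\times\ZZ/(2)=\{g_0=0,g_1,g_2,g_3\}
\]
in such a way that adding $g_1$ is a transition. For $i=1,2,3$, let $\chi_i$ be the character with kernel $\{0,g_i\}$. Thus $\chi_1$ separates purines from pyrimidines. For a function $f$ on $\Gamma$ we write $\langle f\rangle$ for its average and $\tau_if(g)=f(g+g_i)$. The indices $i,j,k$, when they appear together, are $1,2,3$ in some order.

\begin{defn}\rm
The \emph{Kimura matrix} with rates $\mu_1,\mu_2,\mu_3\geq0$ is
$S=\exp\big(\sum_i\mu_i(\tau_i-\mathrm{Id})\big)$.
Its Fourier parameters are the eigenvalues $\lambda_i=e^{-2(\mu_j+\mu_k)}$, for which $S\chi_i=\lambda_i\chi_i$. We put $\theta(S)=\max_i\lambda_i$.
\end{defn}

The branch length is absorbed in the rates. The Kimura matrices are exactly the biologically meaningful parameters of \cite{CFS} that satisfy $\lambda_i\geq\lambda_j\lambda_k$ for all $i$.

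Each edge $e$ of $T$ carries a Kimura matrix $S^e$. The state $\sigma_o$ is uniform on $\Gamma$, and the states $\sigma_v$ evolve away from the root according to these matrices. We write $\Theta_v$ for the product of the numbers $\theta(S^e)$ along the path from $o$ to $v$.

\subsection{The reconstruction problem}
If $T$ is finite, with set of leaves $L$, we measure the information about the root by
\[
I(T)=\max_i\ \E\big[\,\E(\chi_i(\sigma_o)\mid\sigma_L)^2\,\big].
\]
If $T$ is infinite, let $T_n$ be its truncation at depth $n$. The sequence $I(T_n)$ is nonincreasing, and reconstruction is \emph{solvable} if its limit is positive. This agrees with the usual definition, which applies to any Markov model: the distributions of the states at depth $n$, conditioned on two suitable states at the root, stay apart in total variation.

\subsection{Posterior distributions in Fourier coordinates}
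Let $\Delta$ be the simplex of functions $f\geq0$ on $\Gamma$ with $\langle f\rangle=1$. We use the Fourier coordinates \cite{ES}
\[
f=1+X_1\chi_1+X_2\chi_2+X_3\chi_3,\qquad X_i=X_i(f)\in[-1,1].
\]
A \emph{message} is a random point of $\Delta$, taking finitely many values, whose distribution is invariant under $\tau_1,\tau_2,\tau_3$. If $f$ is a message then so is $Sf$, which has coordinates $\lambda_iX_i$. If $f,f'$ are independent messages, their \emph{product} $f*f'$ is the message determined by
\begin{equation}\label{product}
\E\,\phi(f*f')=\E\Big[\langle ff'\rangle\,\phi\Big(\frac{ff'}{\langle ff'\rangle}\Big)\Big]
\end{equation}
for all continuous $\phi$, where terms with $\langle ff'\rangle=0$ are omitted.

In a finite tree, let $f_v(g)$ be four times the probability that $\sigma_v=g$ given the leaves below $v$. This is a message and $I(T)=\max_i\E X_i(f_o)^2$. By Bayes' rule (see \cite{MM}), if the edges $e_1,\dots,e_r$ join $v$ to its children $v_1,\dots,v_r$, then in distribution
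\begin{equation}\label{recursion}
f_v=(S^{e_1}f_{v_1})*\dots*(S^{e_r}f_{v_r}).
\end{equation}

\subsection{A measure of information}
For $f\in\Delta$ let
\[
h_k(f)=1-\big\langle\sqrt{f\cdot\tau_kf}\,\big\rangle .
\]
This is a convex function with values in $[0,1]$, invariant under the $\tau_i$. For a message $f$, the mean $\bar h_k=\E h_k(f)$ is the squared Hellinger distance between the observations produced by two states that differ by $g_k$. The expectation of $\sqrt{f(g)f(g+g_k)}$ does not depend on $g$, so (\ref{product}) gives
\begin{equation}\label{mult}
1-\bar h_k(f*f')=(1-\bar h_k(f))(1-\bar h_k(f')).
\end{equation}

\begin{notation}
We put $\gamma=9/25$ and
\[
N(r,s)=\frac{\max\{5r+2s,\,2r+5s\}}7,\qquad F(x)=x^4-\frac{x^6}6,\qquad \psi(H)=\frac{H}{1-\gamma H}.
\]
For a message $f$ we write $H_i=N(\bar h_j,\bar h_k)$. Note that $g_j$ and $g_k$ are the two substitutions that change $\chi_i$.
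\end{notation}

\begin{defn}\label{defM}\rm
For a message $f$,
\[
M(f)=\max_{i=1,2,3}\ \max\Big\{\E X_i^2,\ \ H_i+\tfrac18\E F(X_i),\ \ \psi(H_i)\Big\}.
\]
\end{defn}

On $[-1,1]$ the function $F$ is even and convex, with values in $[0,5/6]$. In particular, $M(f)\leq\psi(1)=25/16$ for every message.

\begin{rem}
Expected functionals of the posterior are a standard tool in this subject, see \cite{FK,OAIa}. The first entry of Definition \ref{defM} is the quantity to be bounded. It is not subadditive, because information on $\chi_j$ from one subtree and on $\chi_k$ from another gives information on $\chi_i=\chi_j\chi_k$. The second entry ensures that this gain is cancelled by the redundancy between the subtrees. The third is needed when the information is large.
\end{rem}

\section{Evolution along an edge}

The aim of this section is the following contraction property.

\begin{prop}\label{edge}
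For every message $f$ and every Kimura matrix $S$,
\[M(Sf)\leq\theta(S)^2M(f).\]
\end{prop}

We first establish an infinitesimal version as a separate lemma. Consider the vector fields
\[
\LL_0=X_1\partial_1+X_2\partial_2+X_3\partial_3,\qquad
\LL=X_1\partial_1+X_2\partial_2+2X_3\partial_3 ,
\]
where $\partial_i=\partial/\partial X_i$.

\begin{lem}\label{infinitesimal}
Let $\hat h=(5h_j+2h_k)/7$ with $j\neq k$, and let $\LL_*$ be $\LL_0$ or $\LL$. There exist $\nu\in[0,10/7]$ and a convex combination $\hat Q$ of $X_1^2,X_2^2,X_3^2$ such that, in the interior of $\Delta$,
\[
\LL_*\hat h\geq(2+\nu)\hat h-\nu\hat Q .
\]
\end{lem}

\begin{proof}
Write $r_i=\sqrt{f(g_i)}$, $c=X_3$, $Q=X_1^2+X_2^2$, $A_\pm=1\pm c$, $P_+=r_0r_3$ and $P_-=r_1r_2$. If $\av$ denotes the average over the two signs, then
\[
P_\pm^2=A_\pm^2-(X_1\pm X_2)^2,\qquad h_3=\av(A-P),\qquad Q=\av(A^2-P^2).
\]

\emph{The field $\LL_0$.} We have $\LL_0P_\pm=P_\pm-A_\pm/P_\pm$. Since $\av A=1$ and $A_\pm\geq P_\pm$,
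\[
\LL_0h_3-3h_3+\frac Q2=\av\Big[(A-P)\Big(\frac1P-2+\frac{A+P}2\Big)\Big]\geq0.
\]
The analogous inequalities hold for $h_1$ and $h_2$, so $\nu=1$ works.

\emph{The action of $\LL$ on $h_3$.} Here $\LL P_\pm=P_\pm-(1-c^2)/P_\pm$. With $y_\pm=1-P_\pm$ we obtain
\[
V:=4h_3-Q-\LL h_3=\av\frac{y(c^2-y^2)}{1-y}.
\]
Put $h=h_3$ and $B=1-h_2=(r_0r_2+r_1r_3)/2$. We claim that
\begin{equation}\label{Vbound}
V\leq h\cdot\min\Big\{2\big(1-\sqrt{1-h}\big)^2,\ \big(1-B/\sqrt2\big)^2\Big\}.
\end{equation}
Replacing $f$ by $\tau_1f$ if necessary, we may assume that $c\geq0$. Then $y_-\geq c$ and $y_+\geq-c$, so $V\leq0$ unless $y:=y_+$ lies in $(0,c)$. In that case $h\geq(y+c)/2$, and therefore
\[
V\leq h\,\frac{y(c-y)}{1-y}\leq 2h\,\frac{y(h-y)}{1-y}.
\]
By the arithmetic-geometric mean inequality, $y(z-y)/(1-y)\leq(1-\sqrt{1-z})^2$ for $z\leq1$. We apply this with $z=h$ and with $z=c$. As $B\leq\sqrt{1-c^2}\leq\sqrt{2(1-c)}$ by Cauchy--Schwarz, (\ref{Vbound}) follows.

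\emph{The action of $\LL$ on $h_2$.} We have $\LL=D_1+D_2$, where $D_k=X_i\partial_i+X_j\partial_j$ acts on the entries of $f$ by $D_kf=(f-\tau_kf)/2$. Differentiating $B$ gives
\begin{align*}
D_2h_2&=\frac18\Big[\frac{(r_0^2+r_2^2)^2}{r_0r_2}+\frac{(r_1^2+r_3^2)^2}{r_1r_3}\Big]-B\ \geq\ \frac1B-B=2h_2+\frac{h_2^2}{B},\\
D_1h_2&=\frac{B\,(P_+-P_-)^2}{4P_+P_-}\ \geq\ \big(\sqrt{P_+}-\sqrt{P_-}\big)^2\ \geq\ 2(h_2-h)_+ .
\end{align*}
The first line uses Cauchy--Schwarz and $\sum r_i^2=4$. The second uses $B\geq\sqrt{P_+P_-}$ twice. Hence $E:=\LL h_2-2h_2$ is nonnegative and
\[
E+\tfrac{10}7(h-h_2)\ \geq\ \Xi:=\frac{h_2^2}{1-h_2}+\tfrac{10}7(h-h_2)_+\ \geq0 .
\]

\emph{Comparison.} We now prove that
\begin{equation}\label{star}
E+\tfrac{10}7(h_3-h_2)\geq\tfrac52\max\{V,0\}.
\end{equation}
It is enough to show that $\Xi\geq\frac52V$ when $V>0$, in which case $h>0$.

Assume that $h\leq2/3$. The first bound in (\ref{Vbound}) gives
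$\frac52V\leq5h^3/(1+3^{-1/2})^2<2.01\,h^3$. On the other hand, $h_2^2/(1-h_2)\geq4h_2^3$ and $\frac{10}7\geq\frac{45}{14}h^2$. So, with $z=h_2/h$,
\[
\Xi\geq h^3\big(4z^3+\tfrac{45}{14}(1-z)\big)>2.1\,h^3 ,
\]
since the bracket attains its minimum $2.105\ldots$ at $z=\sqrt{15/56}$.

Assume that $h\geq2/3$. By the second bound in (\ref{Vbound}), it suffices that
\[
\frac1B+\frac{17}7B-\frac{24}7+\frac{10}7h\ \geq\ \frac52\,h\Big(1-\frac B{\sqrt2}\Big)^2\qquad(0<B\leq1).
\]
Both sides are affine in $h$. At $h=2/3$ and at $h=1$, their difference multiplied by $B$ is at least
\[
1-4.143B+4.785B^2-0.834B^3\quad\text{and}\quad1-4.5B+5.964B^2-1.25B^3,
\]
respectively. From $(1-B)(B-\frac12)^2\geq0$ we get $B^3\leq2B^2-\frac54B+\frac14$. Thus the two cubics are at least
\[
0.7915-3.1005B+3.117B^2\quad\text{and}\quad0.6875-2.9375B+3.464B^2,
\]
which have negative discriminants. This proves (\ref{star}).

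\emph{Conclusion for $\LL$.} Take $\hat Q=Q/2$. The expression $7\big(\LL\hat h-(2+\nu)\hat h+\nu\hat Q\big)$ equals
\begin{align*}
2E+\tfrac{20}7(h_3-h_2)-5V&\quad\text{for }\hat h=(5h_3+2h_2)/7,\ \nu=10/7,\\
5E+\tfrac{20}7(h_3-h_2)-2V&\quad\text{for }\hat h=(2h_3+5h_2)/7,\ \nu=4/7.
\end{align*}
Both are nonnegative by (\ref{star}) and $E\geq0$. By symmetry the same holds with $h_1$ in place of $h_2$. If $\hat h$ involves only $h_1$ and $h_2$, then $\nu=0$ works, because $\LL h_1\geq2h_1$ and $\LL h_2\geq2h_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{edge}]
By continuity we may assume that $f$ is strictly positive, and by symmetry that $\lambda_1\geq\lambda_2\geq\lambda_3$. The Fourier parameters factor as
\[
(\lambda_1,\lambda_2,\lambda_3)=(1,\alpha,\alpha)\cdot(\beta,\beta,\beta^2)\cdot(\omega,\omega,\omega),
\]
where $\alpha=\lambda_2/\lambda_1$, $\beta=\lambda_3/\lambda_2$ and $\omega=\lambda_1\lambda_2/\lambda_3$ lie in $(0,1]$. Since $\theta(S)=\beta\omega$, we can treat each factor separately. The first is a convex combination of $\mathrm{Id}$ and $\tau_1$. It does not increase $M$, because $X_i^2$, $F(X_i)$ and $h_k$ are convex and invariant under $\tau_1$.

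So let $S$ have parameters $(\theta,\theta,\theta^2)$ or $(\theta,\theta,\theta)$, and let $\LL_*$ be $\LL$ or $\LL_0$ accordingly. Put $t=M(f)$ and $\xi=\min\{t,1\}$. Clearly $\E X_i(Sf)^2\leq\theta^2\xi$, which deals with the first entry of $M$.

Fix $\hat h$ and $\nu$ as in Lemma \ref{infinitesimal}, and let $f_s$ be the message $Sf$ for $\theta=e^{-s}$. The function $\eta(s)=e^{2s}\E\hat h(f_s)$ satisfies $\eta'\leq-\nu(\eta-\xi)$. Hence, with $\kappa=\theta^\nu\in[\theta^{10/7},1]$,
\begin{equation}\label{integrated}
\E\hat h(Sf)\leq\theta^2\big(\kappa\,\E\hat h(f)+(1-\kappa)\xi\big).
\end{equation}
On $[-1,1]$ we have $xF'(x)\geq\frac{18}5F(x)$, so $F(X_i(Sf))\leq\theta^{18/5}F(X_i)\leq\theta^2\kappa F(X_i)$. Together with (\ref{integrated}), this bounds the second entry of $M(Sf)$ by $\theta^2t$.

For the third entry, note that $\psi^{-1}(t)=t/(1+\gamma t)\leq\xi$. By (\ref{integrated}) it is enough to prove that
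\[
\frac{\kappa t}{1+\gamma t}+(1-\kappa)\xi\leq\frac t{1+\gamma zt},\qquad z=\theta^2,
\]
and the worst case is $\kappa=z^{5/7}$. For $0<t\leq1$ the inequality is equivalent to
\[
z^{2/7}\leq1-(1-z)\frac{\gamma t}{1+\gamma t}.
\]
This holds because $z^{2/7}\leq1-\frac27(1-z)$ and $\gamma t/(1+\gamma t)\leq\frac9{34}<\frac27$. For $t\geq1$ the inequality reads
\[
\kappa\,\frac{1+\gamma zt}{1+\gamma t}+(1-\kappa)\Big(\frac1t+\gamma z\Big)\leq1 .
\]
The left-hand side is nonincreasing in $t$, so this follows from the case $t=1$.
\end{proof}

\section{Joining two subtrees}

We now turn to the behaviour of $M$ at a node. Let $c_0=1/24000$.

\begin{prop}\label{node}
Let $f,f'$ be messages with $M(f)\leq t$ and $M(f')\leq t'$, where $t,t'\leq25/16$. Then
\[
M(f*f')\leq t+t'-c_0\,tt'(t+t').
\]
\end{prop}

By symmetry we only need to bound the three entries of $M$ with $i=1$. We may also assume that $f$ and $f'$ are strictly positive. Indeed, replacing $f$ by $(1-\eps)f+\eps$ does not increase $M$ by Proposition \ref{edge}, and (\ref{product}) is continuous as $\eps\to0$. Throughout the section, primed quantities refer to $f'$.

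\subsection{Purines and pyrimidines}
We use coordinates $c,u,w\in(-1,1)$, with $c=X_1$, in which the values of $f$ at $g_0,g_1,g_2,g_3$ are
\[
(1+c)(1+u),\quad(1+c)(1-u),\quad(1-c)(1+w),\quad(1-c)(1-w).
\]
Then $\tau_1$ sends $(c,u,w)$ to $(c,-u,-w)$, and $\tau_2$ sends it to $(-c,w,u)$.

\begin{notation}\label{coords}
Let
\[
K(u,w)=\tfrac12\Big(\sqrt{(1+u)(1+w)}+\sqrt{(1-u)(1-w)}\Big)\in(0,1],
\]
and put $\rho=\sqrt{1-c^2}$, $p=K(u,w)$, $q=K(u,-w)$. These three quantities are invariant under the $\tau_i$, and $h_2=1-\rho p$, $h_3=1-\rho q$. We also write
\begin{gather*}
x=\E c^2,\qquad y=\E\big(c^2-\tfrac12c^4\big),\qquad z=\E\big(c^2-\tfrac18c^4\big),\qquad H=H_1,\\
a=N\big(\E\rho(1-p^2),\,\E\rho(1-q^2)\big),\\
b=N\big(\E\rho(1-p),\,\E\rho(1-q)\big)=H-\E(1-\rho).
\end{gather*}
\end{notation}

\begin{lem}\label{Klemma}
Let $\av$ denote the average over the two choices $(U,W)=(uu',ww')$ and $(U,W)=(uw',wu')$. Then
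\begin{align*}
\av\big(1-K(U,W)^2\big)&\leq(1-p^2)(1-q'^2)+(1-q^2)(1-p'^2),\\
\av\big(1-K(U,W)\big)&\leq2(1-p)(1-q')+2(1-q)(1-p').
\end{align*}
\end{lem}

\begin{proof}
For angles in $(-\pi/2,\pi/2)$ we have $K(\sin\phi_1,\sin\phi_2)=\cos\frac{\phi_1-\phi_2}2$. This gives the identity
\begin{equation}\label{trig}
\Big(\frac{u-w}2\Big)^2=K(u,-w)^2\big(1-K(u,w)^2\big).
\end{equation}
Put $r=(U-W)/2$, $\alpha=pq'$ and $\beta=qp'$. In the two cases,
$4r=(u-w)(u'+w')\pm(u+w)(u'-w')$, so by (\ref{trig})
\begin{equation}\label{avr}
\av r^2=\alpha^2(1-q^2)(1-p'^2)+\beta^2(1-p^2)(1-q'^2).
\end{equation}
By Cauchy--Schwarz, $K(uu',ww')\geq K(u,w)K(u',w')$. We apply this with all choices of signs for $w$ and $w'$, and use $K(u,w)=K(w,u)=K(-u,-w)$. In both cases we get
\[
K(U,-W)\geq\max\{\alpha,\beta\},\qquad K(U,W)\geq\max\{pp',qq'\}\geq\sqrt{\alpha\beta}\geq\min\{\alpha,\beta\}.
\]
By (\ref{trig}), $1-K(U,W)^2=r^2/K(U,-W)^2$, and the first inequality follows from (\ref{avr}). Moreover,
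\[
1-K(U,W)\leq r^2/C,\qquad C=\max\{\alpha,\beta\}^2\,(1+\min\{\alpha,\beta\}).
\]
Now $\alpha^2(1+q)(1+p')\leq2\alpha^2(1+\beta)\leq2C$, and likewise $\beta^2(1+p)(1+q')\leq2C$. So (\ref{avr}) gives the second inequality too.
\end{proof}

\begin{lem}\label{moments}
With Notation \ref{coords},
\begin{align}
\E X_1(f*f')^2&\leq x+x'-2yy'+2aa',\label{second}\\
\E F(X_1(f*f'))&\leq\E F(c)+\E F(c')+6zz'+7.6\,bb'.\label{fourth}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1: reduction to two states.} Fix values of $f$ and $f'$, and put
\[\zeta=1+cc',\qquad Z_0=(c+c')/\zeta,\qquad U=uu',\qquad W=ww'.\]
Let $D_\pm$ be the weight and $Z_\pm$ the first coordinate in (\ref{product}) for the pairs $(f,f')$ and $(f,\tau_1f')$. Then
\[
D_\pm(1+Z_\pm)=\zeta(1+Z_0)(1\pm U),\qquad D_\pm(1-Z_\pm)=\zeta(1-Z_0)(1\pm W).
\]
Thus $D_++D_-=2\zeta$. If $Z$ takes the values $Z_\pm$ with probabilities $D_\pm/2\zeta$, then $Z$ has mean $Z_0$ and $\sqrt{1-Z^2}$ has mean $K(U,W)\sqrt{1-Z_0^2}$. Note also that $\zeta\sqrt{1-Z_0^2}=\rho\rho'$. By Cauchy--Schwarz, $1-Z^2$ has mean at least $K(U,W)^2(1-Z_0^2)$, so
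\[
\tfrac12\sum_\pm D_\pm Z_\pm^2\leq\zeta Z_0^2+\rho\rho'\big(1-K(U,W)^2\big).
\]
The function $F(Z)+1.9\sqrt{1-Z^2}$ is concave on $[-1,1]$. Indeed, this amounts to $(12v-5v^2)(1-v)^{3/2}\leq1.9$ on $[0,1]$, and the maximum, attained at $v=(40-\sqrt{760})/35$, is $1.880\ldots$. By Jensen's inequality,
\[
\tfrac12\sum_\pm D_\pm F(Z_\pm)\leq\zeta F(Z_0)+1.9\,\rho\rho'\big(1-K(U,W)\big).
\]
We take expectations, use the invariance of $f'$ under $\tau_1$ and $\tau_2$, and apply Lemma \ref{Klemma}. For nonnegative numbers we have
\[rs'+sr'\leq2N(r,s)N(r',s').\]
To see this, it suffices by rearrangement to bound $rr'+ss'$ when $r\geq s$ and $r'\geq s'$, and the required inequality is then $rr'+20rs'+20sr'\geq41ss'$. We conclude that
\[
\E X_1(f*f')^2\leq\E\,\zeta Z_0^2+2aa',\qquad\E F(X_1(f*f'))\leq\E\,\zeta F(Z_0)+7.6\,bb'.
\]

\emph{Step 2: two states.} Put $v=c^2$, $v'=c'^2$, $s=v+v'$ and $\omega=vv'$, and let $\av$ be the average over the sign of $c'$. We have
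\[
\eta:=\av\zeta(1-Z_0^2)=\frac{(1-v)(1-v')}{1-\omega},\qquad\av\zeta(1-Z_0^2)^2=\eta^2\,\frac{1+3\omega}{1-\omega}.
\]
First,
\[
\eta\geq(1-v)(1-v')(1+\omega)=1-s+2\big(v-\tfrac12v^2\big)\big(v'-\tfrac12v'^2\big)+\tfrac12\omega^2 ,
\]
which gives (\ref{second}). Next, $1-s+\omega\leq\eta\leq1-\max\{v,v'\}\leq1-\omega$ and $\omega\leq s/2$. Therefore
\begin{align*}
\av\zeta Z_0^4&=(1-\eta)^2+\frac{4\omega\eta^2}{1-\omega}\leq(s-\omega)^2+4\omega\leq v^2+v'^2+6\omega-\tfrac32\omega s,\\
\av\zeta Z_0^6&\geq(1-\eta)^3\geq\max\{v,v'\}^3\geq v^3+v'^3-\tfrac12\omega s .
\end{align*}
It follows that
\[
\av\zeta F(Z_0)-F(c)-F(c')\leq6\omega-\tfrac{17}{12}\omega s\leq6\big(v-\tfrac18v^2\big)\big(v'-\tfrac18v'^2\big),
\]
which gives (\ref{fourth}).
\end{proof}

\subsection{Subadditivity}
In (\ref{second}), the term $2aa'$ is the gain and $2yy'$ is the redundancy. The next two lemmas compare them.

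\begin{lem}\label{abound}
Assume that $M(f)\leq t\leq25/16$ and put $\delta=t-x\geq0$. Then $y+2\delta\geq t/2$, and
\[
a\leq y+2\delta-\frac{t^2}{16},\qquad\qquad \ell a-\frac{\ell^2}4\leq\delta-\frac1{400}\quad\text{for all }\ell\geq1 .
\]
\end{lem}

\begin{proof}
We have $y+2\delta=2t-x-\frac12\E c^4\geq t/2$. From $2(1-\rho)\geq c^2+\frac14c^4+\frac18c^6$ and the second entry of $M$ we get
\[
2b\leq2t-\tfrac14\E F(c)-2\E(1-\rho)\leq y+2\delta .
\]
Since $\rho(1-p^2)\leq2\rho(1-p)-\rho^2(1-p)^2$, and similarly for $q$, concavity and monotonicity of $2r-r^2$ on $[0,1]$ give $a\leq2b-b^2$. We may replace $b$ here by $\max\{b,t/4\}$, which is still at most $(y+2\delta)/2$. This proves the first inequality.

For the second, let $s=1.44$. Maximizing first in $p$ and then in $\rho$,
\[
\ell\rho(1-p^2)+s\rho p+c^2\leq1+\rho\Big(\ell+\frac{s^2}{4\ell}\Big)-\rho^2\leq1+\frac{\ell^2}4+\frac{s^2}8+\frac{s^4}{64}.
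\]
The same holds for $q$. Taking expectations and applying $N$, we obtain
\[
\ell a-\frac{\ell^2}4+x\leq sH+1-s+\frac{s^2}8+\frac{s^4}{64}\leq sH-0.113615 .
\]
Finally, $(1-\gamma H)\big(\psi(H)-sH+\frac19\big)=(0.72H-\frac13)^2$. So $sH\leq t+\frac19$ by the third entry of $M$, and $0.113615-\frac19>\frac1{400}$.
\end{proof}

\begin{lem}\label{elementary}
Let $a,y,\delta$ be nonnegative numbers with $a\leq y+2\delta$ and $\ell a-\ell^2/4\leq\delta$ for $\ell=\max\{1,2a\}$. Assume the same of $a',y',\delta'$. Then
\[2aa'\leq2yy'+\delta+\delta'.\]
\end{lem}

\begin{proof}
The hypothesis gives $\delta\geq a-\frac14$ in all cases, and $\delta\geq a^2$ if $a\geq\frac12$. If $a,a'\geq\frac12$, then $2aa'\leq a^2+a'^2\leq\delta+\delta'$. If $(2a-1)(2a'-1)\leq0$, then $2aa'\leq a+a'-\frac12\leq\delta+\delta'$.

If $a,a'\leq\frac12$, put $\eps=\min\{\delta,a/2\}$, so that $y\geq a-2\eps\geq0$ and $a-\eps\leq\frac14$. Define $\eps'$ in the same way. Then
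\[
2aa'-2yy'\leq4\eps(a'-\eps')+4\eps'(a-\eps)\leq\delta+\delta'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{node}]
We bound each entry of $M(f*f')$ by $t+t'$ minus a saving. As $t,t'\leq25/16$, each saving found below is at least $c_0tt'(t+t')$.

\emph{First entry.} Assume that $t\leq t'$, and put
\[\tilde a=\max\{a,t/8\},\qquad\tilde a'=a'+t'^2/3000.\]
By Lemma \ref{abound}, the triples $(\tilde a,y,\delta)$ and $(\tilde a',y',\delta')$ satisfy the hypotheses of Lemma \ref{elementary}. For the first, note that $t/8<1/4$. For the second, note that $\ell\leq3$ and $3t'^2/3000<1/400$. So (\ref{second}) gives
\[
\E X_1(f*f')^2\leq x+x'-2yy'+2\tilde a\tilde a'-\frac{2\tilde at'^2}{3000}\leq t+t'-\frac{tt'^2}{12000}.
\]

\emph{The Hellinger term.} Let $H^*$ be the value of $H_1$ for $f*f'$. We claim that
\begin{equation}\label{Hstar}
H^*\leq\max\big\{H+H'-HH',\ \ H+\tfrac25H',\ \ \tfrac25H+H'\big\}.
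\end{equation}
By (\ref{mult}), we have to bound $\frac57(r+r'-rr')+\frac27(s+s'-ss')$ for nonnegative numbers with $N(r,s)\leq H$ and $N(r',s')\leq H'$. This expression is affine in each pair. So we may assume that $(r,s)$ is one of the vertices $(0,0)$, $(H,H)$, $(\frac75H,0)$, $(0,\frac75H)$, and similarly for $(r',s')$. If one of the two vertices lies on the diagonal, the value is at most $H+H'-HH'$. If both lie on the first axis, it is $H+H'-\frac75HH'$. In the remaining cases it is at most $H+\frac25H'$ or $\frac25H+H'$. This proves (\ref{Hstar}).

\emph{Third entry.} The derivative of $\psi$ on $[0,1]$ is at most $(25/16)^2$. If $H^*\leq H+\frac25H'$, it follows that $\psi(H^*)\leq t+\frac{125}{128}t'$, and the symmetric case is the same. Otherwise $H^*\leq H'':=H+H'-HH'$. Since $1-\gamma H''\geq(1-\gamma H)(1-\gamma H')$,
\[
\psi(H'')-\psi(H)\leq\psi(H')\frac{1-H}{(1-\gamma H)^2}\leq\psi(H')\big(1-\tfrac7{25}H\big)\leq\psi(H')\big(1-\tfrac16\psi(H)\big).
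\]
The function $t+t'-tt'/6$ is increasing in both variables in our range, so $\psi(H^*)\leq t+t'-tt'/6$.

\emph{Second entry.} Call it $J$. If $H\geq\frac12$, then $t-H\geq\psi(H)-H\geq\frac9{82}$. As $H^*\leq H+H'$ and $F\leq\frac56$, we get
\[J\leq t+t'-\tfrac9{82}+\tfrac5{48}<t+t'-\tfrac1{200}.\]
The case $H'\geq\frac12$ is the same.

Assume now that $H,H'\leq\frac12$, so that $H^*\leq H+H'-HH'$ by (\ref{Hstar}). Put
\[\eps=t-H-\tfrac18\E F(c)\geq0,\qquad\beta=H-\tfrac12z.\]
From $x\leq t$ we get $z-H\leq\eps$, and from $1-\rho\geq c^2/2$ we get $0\leq b\leq\beta$. By (\ref{fourth}),
\begin{align*}
J-t-t'&\leq-\eps-\eps'-HH'+\tfrac34zz'+\tfrac{19}{20}\beta\beta'\\
&=-\eps-\eps'+\tfrac12z(z'-H')+\tfrac12z'(z-H)-\tfrac1{20}\beta\beta'\\
&\leq-\tfrac12(\eps+\eps')-\tfrac1{20}\beta\beta'.
\end{align*}
Since $\E F(c)\leq t$ and $z\leq t$, we have $\beta\geq\frac38t-\eps$. So either $\eps\geq t/4$ or $\beta\geq t/8$, and likewise for $f'$. The saving is therefore at least $\min\{t/8,\,t'/8,\,tt'/1280\}$.
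\end{proof}

\section{The reconstruction threshold}

\subsection{The Kimura model}
We can now prove the main result.

\begin{thm}\label{main}
Let $T$ be a finite rooted tree with an arbitrary Kimura matrix on each edge.
\begin{itemize}
\item[(a)] For every cutset $\Pi$,
\[I(T)\leq\frac{25}{16}\sum_{v\in\Pi}\Theta_v^2.\]
\item[(b)] There is a unit flow $\varphi$ such that
\[I(T)^2\sum_{v\neq o}\big(\Theta_v^{-4}-\Theta_{v^-}^{-4}\big)\varphi(v)^3\leq72000.\]
\end{itemize}
\end{thm}

\begin{proof}
By (\ref{recursion}) and Propositions \ref{edge} and \ref{node},
\[M(f_v)\leq\sum_l\theta(S^{e_l})^2M(f_{v_l}).\]
We iterate this from the root down to $\Pi$, where $M\leq25/16$. As $I(T)\leq M(f_o)$, this proves (a).

For (b) we use the cubic change of variable of \cite{OAIb} and the nonlinear series and parallel laws of \cite{PP}. Let $c_1=c_0/3=1/72000$ and $Y=M+c_1M^3$. This is positive on all the messages in (\ref{recursion}), because every leaf is correlated with its ancestors. Proposition \ref{node} gives $Y(f*f')\leq Y(f)+Y(f')$. Proposition \ref{edge} and the bound $Y^3\leq2M^3$ give
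\[
Y(Sf)\leq\theta^2Y(f)\big(1-\tfrac12c_1(1-\theta^4)Y(f)^2\big),
\]
and hence
\begin{equation}\label{series}
Y(Sf)^{-2}\geq\theta^{-4}Y(f)^{-2}+c_1(\theta^{-4}-1).
\end{equation}
At each node $v$, split the flow among the children in proportions $\varphi_l=Y_l/\sum_mY_m$, where $Y_l=Y(S^{e_l}f_{v_l})$. Then
\[
Y(f_v)^{-2}\geq\Big(\sum_lY_l\Big)^{-2}=\sum_l\varphi_l^3\,Y_l^{-2}.
\]
By (\ref{series}) and induction from the leaves, $Y(f_o)^{-2}$ is at least $c_1$ times the sum in (b). Since $I(T)\leq Y(f_o)$, the claim follows.
\end{proof}

Our first consequence allows the three rates to vary from edge to edge.

\begin{cor}\label{RY}
Let $T$ be an infinite tree whose rates satisfy $\mu^e_1\geq\max\{\mu^e_2,\mu^e_3\}$ on every edge, and let
\[
s_c=\inf\Big\{s>0\ \Big|\ \inf_\Pi\sum_{v\in\Pi}\Theta_v^{2s}=0\Big\}\in[0,\infty].
\]
Multiply all the rates by $s>0$. If $s>s_c$, reconstruction is not solvable. If $s<s_c$, it is solvable, even when only the purine/pyrimidine classes are observed.
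\end{cor}

\begin{proof}
The rescaling replaces $\Theta_v$ by $\Theta_v^s$, so the first assertion follows from Theorem \ref{main}(a).

For the second we use the linear estimator of \cite{EKPS}. Take $s<s'<s_c$. By the max-flow min-cut theorem there are a constant $C$ and a unit flow with $\varphi(v)\leq C\Theta_v^{2s'}$. Let $Z_n=\sum\varphi(v)\Theta_v^{-s}\chi_1(\sigma_v)$, summed over the nodes at depth $n$, and put $R_v=\Theta_v^{-2s}$. As $\lambda_1$ is the largest Fourier parameter on every edge, $\E[Z_n\chi_1(\sigma_o)]=1$ and
\[
\E Z_n^2=1+\sum_{o\neq v\in T_n}(R_v-R_{v^-})\varphi(v)^2\leq1+C\int_1^\infty R^{-s'/s}\,dR<\infty .
\]
Here we bounded one factor $\varphi(v)$ by $CR_v^{-s'/s}$, and read the other as the probability that a random ray passes through $v$. By Cauchy--Schwarz, the information in $Z_n$ is at least $1/\E Z_n^2$, which is bounded away from zero.
\end{proof}

Recall that the \emph{branching number} of $T$ is
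$\br(T)=\inf\{r>0\mid\inf_\Pi\sum_{v\in\Pi}r^{-|v|}=0\}$, where $|v|$ is the depth of $v$.

\begin{cor}\label{regular}
Assume that all edges carry the same Kimura matrix $S$, and let $\theta=\theta(S)$.
\begin{itemize}
\item[(a)] On any infinite tree, reconstruction is solvable if $\br(T)\theta^2>1$ and is not solvable if $\br(T)\theta^2<1$.
\item[(b)] On the $d$-ary tree, $d\geq2$, it is solvable if and only if $d\theta^2>1$. If $d\theta^2=1$, then $I(T_n)=O(n^{-1/2})$.
\item[(c)] On almost every surviving Galton--Watson tree with any offspring distribution of mean $d\in(1,\infty)$, it is solvable if and only if $d\theta^2>1$.
\end{itemize}
\end{cor}

\begin{proof}
After permuting the indices we may assume that $\mu_1$ is the largest rate, so (a) is a case of Corollary \ref{RY}. The branching number is $d$ in (b), and also in (c) by \cite{Lyons}. It remains to treat $d\theta^2=1$.

On the $d$-ary tree, every unit flow satisfies $\sum_{|v|=m}\varphi(v)^3\geq d^{-2m}$. So the sum in Theorem \ref{main}(b) is at least $n(1-d^{-2})$, which proves (b).

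For (c), let $m_n$ be the mean of $M(f_o)$ over the random tree truncated at depth $n$, with $f_o=1$ if there are no nodes at that depth. Let $p_*>0$ be the probability of having at least two children. We keep the saving of Proposition \ref{node} for the first two children and use Jensen's inequality, as in \cite{OAIa}. This gives $m_{n+1}\leq m_n-2c_0p_*\theta^6m_n^3$, so $m_n\to0$. Since $I(T_n)$ is nonincreasing, it tends to zero almost surely.
\end{proof}

Next we consider the inference of the topology from independent sites.

\begin{cor}\label{sites}
Let $S$ be a Kimura matrix with $2\theta^2<1$. Suppose that a method recovers every leaf-labelled complete binary tree with $n=2^h\geq4$ leaves, and matrix $S$ on all edges, from $k$ sites with probability at least $3/4$. Then
\[
k\geq\frac1{700}\Big(\frac n4\Big)^{-2\log_2(2\theta^2)}.
\]
\end{cor}

\begin{proof}
Consider two topologies that differ only in how the four subtrees rooted at depth $2$ are paired. Let $f_1,\dots,f_4$ be the messages of these subtrees, and let $\PP_0$ be the product of their four leaf distributions. For either topology, the density of a site with respect to $\PP_0$ is
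\[
\sum q_{i_1i_2i_3i_4}X_{i_1}(f_1)X_{i_2}(f_2)X_{i_3}(f_3)X_{i_4}(f_4),\qquad X_0=1,
\]
where $q_{i_1i_2i_3i_4}\in[-1,1]$ are the Fourier coordinates of the quartet at depth $2$. They vanish unless the four characters have trivial product \cite{ES}. So there are at most $63$ nonconstant terms, and each has at least two nontrivial factors. These terms are orthogonal under $\PP_0$.

By Theorem \ref{main}(a), $\E X_i(f_l)^2\leq\xi:=\frac{25}{16}(2\theta^2)^{h-2}$ for $i\neq0$. Hence the $\chi^2$-divergence of $k$ sites from $\PP_0^{\otimes k}$ is at most $e^{63k\xi^2}-1$. The two alignments are then at total variation distance at most $(e^{63k\xi^2}-1)^{1/2}$. This distance must be at least $1/2$, so $63k\xi^2\geq\log\frac54$, and the claim follows.
\end{proof}

In the other direction, Roch \cite{Roch} proved that $O(\log n)$ sites suffice for a reversible rate matrix when the branch lengths are positive multiples of a fixed unit and stay below the Kesten--Stigum value. In that setting, then, the change from logarithmic to polynomial sequence length occurs exactly at $2\theta^2=1$ for every irreducible Kimura rate matrix.

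\subsection{The general Markov model}
The result at the critical point allows us to leave the group-based models. The next theorem is a four-state counterpart of \cite{BCMR}, and its proof uses a moment expansion of the kind introduced in \cite{Sly}. For a stochastic matrix $P$, let $\theta(P)$ be the second largest modulus of an eigenvalue.

\begin{thm}\label{open}
Let $d\geq2$ and let $S$ be a Kimura matrix with $\mu_1>\max\{\mu_2,\mu_3\}>0$. For all stochastic $4\times4$ matrices $P$ in a neighborhood of $S$, reconstruction on the $d$-ary tree is solvable if and only if $d\,\theta(P)^2>1$.
\end{thm}

\begin{proof}
Reconstruction is solvable whenever $d\,\theta(P)^2>1$, see \cite{KS,MP}. If the theorem fails, there is a sequence of matrices $P\to S$ with $d\,\theta(P)^2\leq1$ for which it is solvable. In particular $d\theta^2\leq1$, where $\theta=\theta(S)=\lambda_1$. All limits below are taken along this sequence. The entries of $S$ are positive, so we may assume that those of $P$ are bounded away from zero.

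Let $\pi$ be the stationary distribution of $P$, regarded as a linear form on $\RR^4$, and give the root this distribution. Let $1+u_n\in\RR^4$ be the density, with respect to $\pi$, of the posterior of the root given level $n$. This is a bounded reverse martingale. Its limit $1+u$ satisfies $\E u=0$ and $\pi(u)=0$, and solvability means that $x:=\E\langle u^2\rangle>0$. For each fixed $n$ we have $x\leq\E\langle u_n^2\rangle$, and the right-hand side is continuous in $P$. By Corollary \ref{regular}(b), it follows that $x\to0$.

Let $v_1,\dots,v_d$ be independent copies of $Pu$, and put $w=\prod_l(1+v_l)$, with coordinatewise products. Bayes' rule and the limit $n\to\infty$ give, for every polynomial $\phi$,
\[
\E\phi(u)=\E\,\Psi(v_1,\dots,v_d),\qquad\Psi=\pi(w)\,\phi\big(w/\pi(w)-1\big).
\]
Take $\phi$ homogeneous of degree $2$ or $4$, with bounded coefficients. The derivatives of $\Psi$ of any fixed order are then uniformly bounded, and $\Psi(v,0,\dots,0)=\phi(v)$. Write the distribution of each $v_l$ as the point mass at $0$ plus a remainder, and expand the product. As $\E v_l=0$, Taylor's formula shows that a term with $m$ remainders is $O(x^m)$. More precisely,
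\begin{equation}\label{expansion}
\E\phi(u)=d\,\E\phi(Pu)+\binom d2\E\,\Psi_{2,2}(v_1,v_2)+O\big(x\,\E\|u\|^3+x^3\big),
\end{equation}
where $\Psi_{2,2}$ is the Taylor term of bidegree $(2,2)$ of $\Psi(v_1,v_2,0,\dots,0)$.

In particular, $\E u^{\otimes r}=d\,P^{\otimes r}\,\E u^{\otimes r}+O(x^2)$ for $r=2,4$. Every limit point of the bounded sequence $x^{-1}\E u^{\otimes r}$ is therefore fixed by $d\,S^{\otimes r}$, and it lies in the $r$-th tensor power of the span of $\chi_1,\chi_2,\chi_3$. For $r=4$ it must vanish, since $d\theta^4<1$. By Cauchy--Schwarz, $\E\|u\|^3=o(x)$. For $r=2$ it has trace one. As $\lambda_2,\lambda_3<\theta$, this forces $d\theta^2=1$ and $x^{-1}\E u^{\otimes2}\to\chi_1\otimes\chi_1$.

The eigenvalue $\theta$ of $S$ is simple. So there are linear forms $\ell$, converging to $\langle\chi_1\,\cdot\,\rangle$, with $\ell(Pu)=\theta(P)\ell(u)$ and $\ell(1)=0$. For $\phi=\ell^2$ we have
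\[
\Psi(v_1,v_2,0,\dots,0)=\frac{\ell(v_1+v_2+v_1v_2)^2}{1+\pi(v_1v_2)},
\]
so $\Psi_{2,2}=\ell(v_1v_2)^2-2\ell(v_1)\ell(v_2)\pi(v_1v_2)$. Since $\chi_1^2=1$, equation (\ref{expansion}) becomes
\[
\big(1-d\,\theta(P)^2\big)\,\E\,\ell(u)^2=\big(-d(d-1)\theta^4+o(1)\big)x^2 .
\]
The left-hand side is nonnegative and the right-hand side is eventually negative, which is a contradiction.
\end{proof}

No symmetry or reversibility is required of $P$. The theorem applies, for instance, to HKY matrices with a transition bias when the base frequencies are close enough to uniform. The proof does not give the size of the neighborhood.

\begin{rem}\label{scope}
A Kimura matrix $S$ is the product of the Jukes--Cantor matrix with eigenvalue $\theta(S)$ and another stochastic matrix only if its two smaller rates coincide. Indeed, the second factor has a Fourier parameter equal to $1$, and this forces the other two to be equal. So comparison with the Jukes--Cantor model of \cite{OAIa,OAIb} by adding noise reaches only that subfamily.

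Some hypothesis on the matrices is necessary, because with negative Fourier parameters the Kesten--Stigum bound can fail to be exact \cite{MSS}. We have not determined the threshold for all the biologically meaningful parameters of \cite{CFS}: those with $\lambda_i<\lambda_j\lambda_k$, which do not arise from Kimura rates, lie outside Theorem \ref{main}.
\end{rem}

\begin{example}
Consider the binary tree with substitution rates in the proportion $\mu_1:\mu_2:\mu_3$, where $\mu_1$ is the largest and $\mu_2+\mu_3>0$. Measure the common branch length in expected substitutions per site. By Corollary \ref{regular}, the root can be reconstructed if and only if this length is smaller than
\[
\frac{\mu_1+\mu_2+\mu_3}{\mu_2+\mu_3}\cdot\frac{\log2}4 .
\]
This value is $0.260$ for $1:1:1$, it is $0.289$ for $2:2:1$, and it is $0.462$ for $5:2:1$. It depends on the transition/transversion ratio, but not on how the transversions are divided between their two types.
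\end{example}

\end{document}
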